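\documentclass[11pt]{article}
\usepackage{mathtools}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\Diffmu}{\mathcal{D}_{\mu}}
\newcommand{\Diffc}{\mathcal{D}_{\mu,c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\llangle}{\langle\!\langle}
\newcommand{\rrangle}{\rangle\!\rangle}

\title{Shortest Paths and Exact Distances\\ for Rotational Ideal Fluid Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Ideal fluid flows are geodesics in the volume-preserving diffeomorphism group, but the standard criterion shows that they are shortest paths only for a short time. We prove that every rotational flow $X=u(r)\partial_\theta$ of the disc is the shortest path in its homotopy class for all time. This gives its exact cut time, the exact $L^2$ distance between any two twist maps, and an isometric copy of Hilbert space in the completed group of compactly supported area-preserving diffeomorphisms. The proof rests on a sharp lower bound for the length of an arbitrary incompressible planar motion in terms of the winding of its particles. The bound is also attained by an explicit family of unsteady solutions of the Euler equation. These have nonpositive curvature in every section containing their velocity, and they exhibit nonlinear inviscid damping to any prescribed smooth, non-rigid rotational flow.
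\end{abstract}

\section*{Introduction}

Let $M$ be a compact Riemannian manifold filled with an ideal fluid, and let $\Diffmu(M)$ be its group of volume-preserving diffeomorphisms. A path $\eta(t)$ in this group has length $L=\int\lVert\dot\eta\rVert_{L^2}\,dt$, and the infimum of the lengths of paths between two configurations is their distance. By the work of Arnold \cite{Arnold} and of Ebin and Marsden \cite{EM}, the geodesics are the solutions of the Euler equation. Their action is thus stationary, and one would like to know for how long it is really least. In finite dimensions curvature often decides this: on a complete manifold of nonpositive curvature, every geodesic is the shortest path in its homotopy class. No such argument applies to $\Diffmu(M)$, whose curvature generally takes both signs and whose metric is weak.

The basic examples are the rotational flows $X=u(r)\partial_\theta$. Preston \cite{Preston} proved that on the disc $D^2$ every section containing $X$ has nonpositive curvature, so that there are no conjugate points. Washabaugh and Preston \cite{WP} found the opposite behavior for the same field among axisymmetric flows on $D^2\times S^1$: if $(ru^2)'>0$, these sections all have positive curvature and conjugate points do occur. Both results concern infinitesimally close paths. For comparison with distant paths the standard tool is Brenier's theorem \cite{Brenier} that a flow in a convex domain minimizes on $[0,t]$ if its pressure satisfies $t^2\nabla^2p\le\pi^2$; see \cite{DHM} for a recent version on the torus. For $X$ the eigenvalues of $\nabla^2p$ are $u^2$ and $(ru^2)'$, so this covers only a bounded time interval. In three dimensions such a restriction is unavoidable, since Shnirelman \cite{Shnirelman} showed that the group of the cube has finite diameter. In two dimensions, Drivas, Misio{\l}ek, Shi and Yoneda \cite{DMSY} studied cut points and noted that the rigid rotation of the disc has one, although it has no conjugate point.

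At large scales the known results are topological. Eliashberg and Ratiu \cite{ER} proved that the diameter is infinite for the disc. Gambaudo and Lagrange \cite{GL} bounded length from below by the average winding of pairs of particles, and related braid invariants give quasi-isometric embeddings of $\mathbb{Z}^n$ or $\mathbb{R}^n$ for every finite $n$ \cite{BG,BS}. Since these estimates lose a multiplicative constant, they do not identify shortest paths.

In this paper we find the sharp form of the winding estimate and use it to compute distances exactly. For a smooth radial function $\varphi$ on $D^2$ let
\begin{equation}\label{norm}
\lVert\varphi\rVert^2=2\pi\int_0^1\varphi(r)^2\,r^3\,dr,
\end{equation}
and let $\eta_\varphi$ be the twist map $(r,\theta)\mapsto(r,\theta+\varphi(r))$. Our main result, Theorem \ref{distancetheorem}, is that
\begin{equation}\label{distanceformula}
\dist(\eta_\varphi,\eta_\chi)=\min_{k\in\mathbb{Z}}\,\lVert\varphi-\chi+2\pi k\rVert
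\end{equation}
in $\Diffmu(D^2)$, with no assumption on the size, sign or monotonicity of $\varphi$ and $\chi$. The integer $k$ accounts for full turns of the whole disc. The flow of $u(r)\partial_\theta$ is shortest in its homotopy class forever, and it is shortest among all paths precisely up to the time
\begin{equation}\label{cuttime}
t_{\mathrm{cut}}=\frac{\pi}{4\,\bigl\lvert\int_0^1u(r)\,r^3\,dr\bigr\rvert},
\end{equation}
which is infinite when the angular momentum vanishes. For compactly supported twists of the plane or of a flat torus the integer disappears. Every compactly supported rotational flow then minimizes for all time, and the twist maps form a subgroup isometric to a dense subspace of Hilbert space. (The analogous statement for shear flows of the torus is elementary, since their particles move in straight lines. Here the particles stay in a bounded set, and the distance grows only because they braid.)

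The circles need not be concentric. For a foliation of the disc by circles with smoothly varying centers we construct maps $\eta_\varphi$ which still satisfy \eqref{distanceformula}. The paths $t\mapsto\eta_{tu}$ are then explicit smooth solutions of the Euler equation, in general unsteady. We show that they can relax to $u(r)\partial_\theta$ as $t\to\pm\infty$ while losing an arbitrarily large amount of enstrophy. We also show that they have nonpositive curvature in every section containing their velocity. Which fields have this last property is a question left open in \cite{WP}.

The analytic core is Theorem \ref{cauchytheorem}, an inequality for linear combinations of the Cauchy transforms of nested sets. The case of one set was conjectured by Fleeman and Khavinson \cite{FK} and recently proved by Wang and Zhang \cite{WZ}. That case corresponds to rigid rotation, whereas we need any number of sets and coefficients of both signs. Our proof attaches an operator to a union of discs. This idea comes from the theory of hyponormal operators with rank-one self-commutator, due to Pincus and Carey and developed for planar domains by Gustafsson and Putinar \cite{GP,GP2}. We construct the operators directly, so no result of that theory is assumed.

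\section*{The Inequality for Cauchy Transforms}

We identify $\mathbb{R}^2$ with $\mathbb{C}$ and write $\lvert A\rvert=\mu(A)$ for area. The Cauchy transform of a bounded measurable set $A$ is
$$w_A(z)=\frac1\pi\int_A\frac{d\mu(\zeta)}{z-\zeta}.$$
If $B$ is the disc with center $c$ and radius $r$, then $w_B=\bar z-\bar c$ on $B$ and $w_B=r^2/(z-c)$ outside $B$. The integral of $1/\lvert z-\zeta\rvert$ over a set of given area is largest for a disc centered at $z$, so
\begin{equation}\label{continuity}
\sup\,\lvert w_A-w_{A'}\rvert\le2\sqrt{\lvert A\triangle A'\rvert/\pi}.
\end{equation}

We will build our sets one disc at a time. Let $A$ be a finite union of disjoint closed discs. A \emph{model} for $A$ consists of a complex Hilbert space $H$, a bounded operator $T$ on $H$ with spectrum in $A$, and a vector $\xi\in H$, such that
\begin{align}
\lVert T^*h\rVert^2+\lvert\langle h,\xi\rangle\rvert^2&\le\lVert Th\rVert^2&&\text{for all }h\in H,\label{hyponormal}\\
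\langle g(T)\xi,\xi\rangle&=\frac1\pi\int_Ag\,d\mu&&\text{for all $g$ holomorphic near }A.\label{moments}
\end{align}
Inner products are linear in the first variable, and $g(T)$ is given by the Riesz functional calculus. The empty set has the model $H=\{0\}$. From \eqref{moments} we get
\begin{equation}\label{resolvent}
\lVert\xi\rVert^2=\frac{\lvert A\rvert}{\pi}\qquad\text{and}\qquad w_A(z)=\langle(z-T)^{-1}\xi,\xi\rangle\quad\text{for }z\notin A.
\end{equation}

Suppose that $A$ is disjoint from the closed unit disc, so that $\lVert T^{-n}\rVert$ decays geometrically. Let $\widehat H$ be the Hilbert space of square-summable sequences $y=(y_0,y_1,\dots)$ with $y_n=(v_n,\gamma_n)\in H\oplus\mathbb{C}$, and let $H'$ be the closed subspace defined by
\begin{equation}\label{recursion}
v_n=\gamma_n\xi+Tv_{n+1}\qquad\text{for all }n\ge0.
\end{equation}
This will be the model space for the union of $A$ and the unit disc. We first produce some vectors normal to it.

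\begin{lemma}\label{normallemma}
For $h\in H$ put $h_n=T^{-n}h$, and define $\Lambda h\in\widehat H$ by
$$(\Lambda h)_0=\big(h_1,\,-\langle h_1,\xi\rangle\big),\qquad(\Lambda h)_n=\big(h_{n+1}-T^*h_n,\,-\langle h_{n+1},\xi\rangle\big)\quad\text{for }n\ge1.$$
Then $\Lambda h$ is orthogonal to $H'$, and $\lVert\Lambda h\rVert\le\lVert h\rVert$.
\end{lemma}

\begin{proof}
All the series below converge absolutely, since $h_n$ decays geometrically. For $y\in H'$ we have
$$\langle y,\Lambda h\rangle=\sum_{n\ge0}\langle v_n-Tv_{n+1}-\gamma_n\xi,\,h_{n+1}\rangle=0.$$
Using $\langle h_{n+1},T^*h_n\rangle=\lVert h_n\rVert^2$ and then \eqref{hyponormal}, we obtain
\begin{align*}
\lVert\Lambda h\rVert^2&=\lVert h_1\rVert^2+\sum_{n\ge1}\Big(\lVert h_{n+1}\rVert^2-2\lVert h_n\rVert^2+\lVert T^*h_n\rVert^2+\lvert\langle h_n,\xi\rangle\rvert^2\Big)\\
&\le\lVert h_1\rVert^2+\sum_{n\ge1}\Big(\lVert h_{n+1}\rVert^2-2\lVert h_n\rVert^2+\lVert h_{n-1}\rVert^2\Big)=\lVert h\rVert^2.\qedhere
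\end{align*}
\end{proof}

\begin{proposition}\label{addingdisc}
Let $(H,T,\xi)$ be a model for $A$, let $B$ be a closed disc disjoint from $A$, and let $A'=A\cup B$. Then $A'$ has a model $(H',T',\xi')$ such that, for every $\lambda\in\mathbb{R}$ and every $g$ holomorphic near $A'$,
\begin{equation}\label{step}
\frac1\pi\int_B\lvert g+\lambda w_{A'}\rvert^2\,d\mu+\big\lVert(g+\lambda w_B)(T)\xi\big\rVert^2\le\lVert g(T')\xi'\rVert^2+\lambda^2\,\frac{\lvert A'\rvert^2-\lvert A\rvert^2}{2\pi^2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $B$ have center $c$ and radius $r$. Since $T^*T-TT^*$ does not change when a constant is added to $T$, the triple $(H,(T-c)/r,\xi/r)$ is a model for $(A-c)/r$. If we also replace $g(z)$ by $g(c+rz)/r$, every term of \eqref{step} is divided by $r^4$. We may therefore assume that $B$ is the unit disc.

Take $H'$ as in \eqref{recursion}, and set
$$T'y=\big((Tv_0,0),\,y_0,\,y_1,\dots\big),\qquad\xi'=\big((\xi,1),\,0,\,0,\dots\big).$$
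Both of these satisfy \eqref{recursion} when $y$ does. The solution of \eqref{recursion} with given $v_0$ and $(\gamma_n)\in\ell^2$ is $v_n=T^{-n}v_0-\sum_{j<n}\gamma_jT^{j-n}\xi$, which is square-summable by Young's inequality. Thus $y\mapsto(v_0,\sum\gamma_nz^n)$ is a linear homeomorphism of $H'$ onto the direct sum of $H$ and the Hardy space of $B$. It carries $\xi'$ to $(\xi,1)$, and $T'$ to the direct sum of $T$ and multiplication by $z$. Hence the spectrum of $T'$ lies in $A'$, and
\begin{equation}\label{calculus}
y=g(T')\xi'\quad\text{has}\quad v_0=g(T)\xi,\quad\gamma_n=g^{(n)}(0)/n!.
\end{equation}
Since $\langle y,\xi'\rangle=\langle v_0,\xi\rangle+\gamma_0$, the mean value property gives \eqref{moments} for $A'$.

Next we verify \eqref{hyponormal}. Given any $y\in H'$, let $y^+=(y_1,y_2,\dots)\in H'$ and $e=((T^*v_0,0),0,\dots)\in\widehat H$. For all $x\in H'$ we have $\langle T'x,y\rangle=\langle x,e+y^+\rangle$. By Lemma \ref{normallemma}, $T'^*y$ is therefore the orthogonal projection of $e+y^+-\Lambda v_0$ onto $H'$, and $y^+$ is orthogonal to $\Lambda v_0$. Using $Tv_1-v_0=-\gamma_0\xi$, we find
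\begin{align*}
\lVert T'^*y\rVert^2&\le\lVert T^*v_0\rVert^2+2\re\langle v_1-T^{-1}v_0,\,T^*v_0\rangle+\lVert y^+\rVert^2+\lVert v_0\rVert^2\\
&\le\lVert Tv_0\rVert^2-\lvert\langle v_0,\xi\rangle\rvert^2-2\re\big(\gamma_0\langle\xi,v_0\rangle\big)+\lVert y\rVert^2-\lvert\gamma_0\rvert^2\\
&=\lVert T'y\rVert^2-\lvert\langle y,\xi'\rangle\rvert^2.
\end{align*}
So $(H',T',\xi')$ is a model.

Finally take $y=g(T')\xi'$ and $h=\lambda\xi$. By \eqref{resolvent} and \eqref{calculus}, the Taylor coefficients of $g+\lambda w_A$ on $B$ are $\beta_n=\gamma_n-\langle h_{n+1},\xi\rangle$. Since $w_B=1/z$ near $A$, we also have $(g+\lambda w_B)(T)\xi=v_0+h_1$. All of these are among the components of $y+\Lambda h$, so Lemma \ref{normallemma} gives
$$\sum_{n\ge0}\lvert\beta_n\rvert^2+\big\lVert(g+\lambda w_B)(T)\xi\big\rVert^2\le\lVert y+\Lambda h\rVert^2\le\lVert y\rVert^2+\lambda^2\frac{\lvert A\rvert}{\pi}.$$
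On $B$ we have $w_{A'}=\bar z+w_A$, and $\bar z$ is orthogonal in $L^2(B)$ to the holomorphic functions. Hence
$$\frac1\pi\int_B\lvert g+\lambda w_{A'}\rvert^2\,d\mu=\frac{\lambda^2}{2}+\sum_{n\ge0}\frac{\lvert\beta_n\rvert^2}{n+1}\le\frac{\lambda^2}2+\sum_{n\ge0}\lvert\beta_n\rvert^2.$$
These two estimates imply \eqref{step}, because $\frac12+\frac{\lvert A\rvert}{\pi}=\frac{\lvert A'\rvert^2-\lvert A\rvert^2}{2\pi^2}$.
\end{proof}

When we add the discs in succession, the operator terms in \eqref{step} cancel.

\begin{theorem}\label{cauchytheorem}
Let $A_1\subset A_2\subset\dots\subset A_N$ be bounded measurable subsets of $\mathbb{C}$, and let $m_1,\dots,m_N$ be real numbers. Then
\begin{equation}\label{cauchyinequality}
\int_{\mathbb{C}}\Big\lvert\sum_{j}m_j\one_{A_j}w_{A_j}\Big\rvert^2\,d\mu\le\frac1{2\pi}\sum_{j,l}m_jm_l\,\lvert A_j\cap A_l\rvert^2.
\end{equation}
Equality holds if all the $A_j$ are discs, whether concentric or not.
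\end{theorem}

\begin{proof}
Put $A_0=\emptyset$, $E_j=A_j\setminus A_{j-1}$, $\lambda_j=m_j+\dots+m_N$, and $g_j=\sum_{l>j}\lambda_lw_{E_l}$. On $E_j$ the sum on the left side is $g_j+\lambda_jw_{A_j}$, so \eqref{cauchyinequality} says that
\begin{equation}\label{layered}
\sum_j\int_{E_j}\lvert g_j+\lambda_jw_{A_j}\rvert^2\,d\mu\le\frac1{2\pi}\sum_j\lambda_j^2\big(\lvert A_j\rvert^2-\lvert A_{j-1}\rvert^2\big).
\end{equation}

Suppose first that the $E_j$ are disjoint closed discs. Proposition \ref{addingdisc} gives successive models $(H_j,T_j,\xi_j)$ for the $A_j$, and $g_j$ is holomorphic near $A_j$. Let $s_j=\lVert g_j(T_j)\xi_j\rVert^2$. Since $g_{j-1}=g_j+\lambda_jw_{E_j}$, inequality \eqref{step} reads
$$\frac1\pi\int_{E_j}\lvert g_j+\lambda_jw_{A_j}\rvert^2\,d\mu\le s_j-s_{j-1}+\lambda_j^2\,\frac{\lvert A_j\rvert^2-\lvert A_{j-1}\rvert^2}{2\pi^2}.$$
We have $s_0=0$ because $H_0=\{0\}$, and $s_N=0$ because $g_N=0$. Summing over $j$ gives \eqref{layered}.

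By inserting intermediate sets with coefficient zero, we get \eqref{cauchyinequality} when each $E_j$ is a finite union of closed discs and all these discs are disjoint. In general, approximate the $E_j$ in measure by compact subsets, then by disjoint open neighborhoods of these, and then, using the Vitali covering theorem, by finitely many disjoint closed discs in each neighborhood. Both sides pass to the limit by \eqref{continuity}.

Finally, if $B\subset B'$ are discs with centers $c$ and $c'$, and $B$ has radius $r$, then
\begin{equation}\label{gram}
\int_B(z-c)\overline{(z-c')}\,d\mu=\frac{\pi r^4}{2}=\frac{\lvert B\rvert^2}{2\pi}.
\end{equation}
This proves the statement about equality.
\end{proof}

\section*{The Formula for Distance}

Let $M\subset\mathbb{C}$ be a compact domain with smooth boundary, and let $\eta(t)\colon M\to\mathbb{C}$, $0\le t\le t_1$, be a path of area-preserving embeddings. All our paths are continuous and piecewise smooth in $(t,a)$, with finitely many break times. We do not require $\eta(t)$ to preserve $M$. The \emph{winding} of two distinct particles $a,b\in M$ is the total angle through which the segment between them turns:
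$$\Theta(a,b)=\int_0^{t_1}\im\frac{\dot\eta(t,a)-\dot\eta(t,b)}{\eta(t,a)-\eta(t,b)}\,dt.$$
It is symmetric, bounded, and continuous off the diagonal, and modulo $2\pi$ it depends only on the endpoints of the path. The next theorem is our sharp counterpart of the estimate in \cite{GL}. We rank the particles in any way we like, and let each one wind around those of lower rank.

\begin{theorem}\label{windingtheorem}
Let $\rho\colon M\to\mathbb{R}$ be a measurable function whose level sets have area zero. Let $M_a=\{b:\rho(b)<\rho(a)\}$, and let $\overline\Theta(a)$ be the mean of $\Theta(a,\cdot)$ over $M_a$. Then the length $L=\int_0^{t_1}\lVert\dot\eta\rVert_{L^2(M)}\,dt$ satisfies
\begin{equation}\label{windinginequality}
L^2\ge\frac1\pi\int_M\lvert M_a\rvert\,\overline\Theta(a)^2\,d\mu(a).
\end{equation}
\end{theorem}

\begin{proof}
Let $X=\dot\eta\circ\eta^{-1}$. For a measurable set $A\subset M$ write $A(t)=\eta(t,A)$. Changing variables and using the symmetry between $z$ and $\zeta$, we get
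$$\iint_{A\times A}\Theta=\int_0^{t_1}\im\iint_{A(t)\times A(t)}\frac{X(z)-X(\zeta)}{z-\zeta}\,d\mu\,d\mu\,dt=2\pi\int_0^{t_1}\im\int_{A(t)}X\,w_{A(t)}\,d\mu\,dt.$$
Now take nested sets $A_j\subset M$ and let $W=\sum m_j\one_{A_j\times A_j}$, so that $\iint W^2=\sum m_jm_l\lvert A_j\cap A_l\rvert^2$. The sets $A_j(t)$ stay nested and keep their areas. Applying the Cauchy--Schwarz inequality and Theorem \ref{cauchytheorem} at each time gives
\begin{equation}\label{weighted}
\Big\lvert\iint W\Theta\Big\rvert\le L\,\Big(2\pi\iint W^2\Big)^{1/2}.
\end{equation}

Let $f$ be a real simple function on $M$. Put $W_f(a,b)=f(a)$ if $\rho(a)>\rho(b)$, and $W_f(a,b)=f(b)$ otherwise. Cut $M$ along level sets of $\rho$ into $n$ bands of equal area, and cut each band according to the values of $f$. List the pieces as $E_1,\dots,E_N$, taking the bands in order of increasing $\rho$, and let $\lambda_j$ be the value of $f$ on $E_j$, with $\lambda_{N+1}=0$. For $A_j=E_1\cup\dots\cup E_j$ and $m_j=\lambda_j-\lambda_{j+1}$, the kernel $W$ equals $\lambda_{\max(j,l)}$ on $E_j\times E_l$. It is bounded by $\sup\lvert f\rvert$, and it agrees with $W_f$ except on pairs lying in a common band, which have measure $\lvert M\rvert^2/n$. Letting $n\to\infty$, we see that \eqref{weighted} holds for $W_f$. This means that
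$$\Big\lvert\int_M\lvert M_a\rvert\,f(a)\,\overline\Theta(a)\,d\mu(a)\Big\rvert\le L\,\Big(\pi\int_M\lvert M_a\rvert\,f(a)^2\,d\mu(a)\Big)^{1/2}.$$
Letting $f$ tend uniformly to $\overline\Theta$ gives \eqref{windinginequality}.
\end{proof}

We now construct motions for which \eqref{windinginequality} is an equality. Let $\mathcal{R}$ be the space of real functions on $[0,1]$ which are smooth in $r^2$, with the norm \eqref{norm}. Fix a complex function $c$ on $[0,1]$, also smooth in $r^2$, with
\begin{equation}\label{centers}
c(1)=0\qquad\text{and}\qquad\max\,\lvert c'(r)\rvert<1.
\end{equation}
The circles with center $c(r)$ and radius $r$ are strictly nested and fill $D^2$. For $\varphi\in\mathcal{R}$ define
\begin{equation}\label{maps}
c_\varphi(r)=-\int_r^1c'(s)\,e^{i\varphi(s)}\,ds,\qquad\Psi_\varphi(re^{i\theta})=c_\varphi(r)+re^{i(\theta+\varphi(r))},\qquad\eta_\varphi=\Psi_\varphi\circ\Psi_0^{-1}.
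\end{equation}
Thus $\eta_\varphi$ moves each circle rigidly, turning it through the angle $\varphi(r)$. If $c=0$ it is the ordinary twist map. Note that $\eta_{\varphi+2\pi}=\eta_\varphi$, and that $\eta_\varphi$ is the identity near $\partial D^2$ if $\varphi$ vanishes near $r=1$.

\begin{lemma}\label{flatlemma}
Each $\eta_\varphi$ belongs to $\Diffmu(D^2)$. For $\chi,u\in\mathcal{R}$, the path $t\mapsto\eta_{\chi+tu}$, $0\le t\le t_1$, has constant speed $\lVert u\rVert$. Its mean winding with respect to $\rho=\lvert\Psi_0^{-1}\rvert$ is $\overline\Theta(a)=t_1u(\rho(a))$.
\end{lemma}

\begin{proof}
The function $c_\varphi$ is smooth in $r^2$. Extended by zero for $r>1$, it has Lipschitz constant less than one. Hence $z\mapsto z+c_\varphi(\lvert z\rvert)$ is a bijection of the plane which fixes the exterior of $D^2$, and so it is a smooth bijection of $D^2$. The map $\Psi_\varphi$ is its composition with a twist, and has Jacobian
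$$1+\re\big(c_\varphi'(r)\,e^{-i(\theta+\varphi(r))}\big)=1+\re\big(c'(r)\,e^{-i\theta}\big).$$
This is positive and independent of $\varphi$, so $\eta_\varphi$ is an area-preserving diffeomorphism.

Write $C(t,r)=c_{\chi+tu}(r)$, so that $C_{rt}=iuC_r$ and $C(t,1)=0$. Fix $t$, and let $B_r$ be the closed disc with center $C(t,r)$ and radius $r$. The particle at $z\in\partial B_r$ has velocity
\begin{equation}\label{killing}
V(r,z)=C_t+iu(r)(z-C),\qquad\text{and}\qquad\partial_rV(r,z)=iu'(r)(z-C).
\end{equation}
Integrate the last equation from $r$ to $1$, and note that $z\in B_s$ if and only if $s\ge r$. We find that the velocity field is a superposition of rigid rotations of the discs $B_s$:
\begin{equation}\label{velocity}
X(t,z)=\int_{[0,1]}\one_{B_s}(z)\,i\big(z-C(t,s)\big)\,dm(s),\qquad dm=u(1)\,\delta_1-u'(s)\,ds.
\end{equation}
Since $m([r,1])=u(r)$, formula \eqref{gram} gives
$$\lVert X\rVert_{L^2}^2=\frac\pi2\iint\min(s,s')^4\,dm(s)\,dm(s')=2\pi\int_0^1u(r)^2\,r^3\,dr.$$

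Finally fix $z\in\partial B_r$, and average $\im\frac{X(z)-X(\zeta)}{z-\zeta}$ over $\zeta\in B_r$. Each rotation in \eqref{velocity} with $s\ge r$ contributes $1$. Each one with $s<r$ contributes a multiple of $\int_{B_s}\frac{\zeta-C(t,s)}{z-\zeta}\,d\mu(\zeta)$, which vanishes by the mean value property. The average is therefore $m([r,1])=u(r)$, and integrating in time gives $\overline\Theta$.
\end{proof}

We write $\Diffc(\mathbb{R}^2)$ for the group of compactly supported area-preserving diffeomorphisms of the plane. As usual, a path in this group is supported in a fixed compact set.

\begin{theorem}\label{distancetheorem}
Let $c$ satisfy \eqref{centers}, and let $\varphi,\chi\in\mathcal{R}$.
\begin{enumerate}
\item[(a)] In $\Diffmu(D^2)$ we have $\dist(\eta_\varphi,\eta_\chi)=\min_{k\in\mathbb{Z}}\lVert\varphi-\chi+2\pi k\rVert$. Moreover the path $\eta_{\chi+t(\varphi-\chi)}$, $0\le t\le1$, is shortest among all paths homotopic to it with fixed endpoints.
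\item[(b)] Suppose that $\varphi$ and $\chi$ vanish near $r=1$, and extend the maps by the identity to the plane or to a flat torus $\mathbb{T}^2$ containing $D^2$. Then $\dist(\eta_\varphi,\eta_\chi)=\lVert\varphi-\chi\rVert$, both in $\Diffc(\mathbb{R}^2)$ and in $\Diffmu(\mathbb{T}^2)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The paths of Lemma \ref{flatlemma} with $u=\varphi-\chi+2\pi k$ give the upper bounds, where in (b) we take $k=0$.

For the lower bound in (a), let $\Theta_0$ be the winding of the path $\eta_{\chi+t(\varphi-\chi)}$, and let $\Theta$ be that of any other path with the same endpoints. The difference $\Theta-\Theta_0$ is continuous and takes values in $2\pi\mathbb{Z}$. The set of pairs of distinct points of $D^2$ is connected, so the difference is a constant $2\pi k$. By Lemma \ref{flatlemma} we have $\overline\Theta=(\varphi-\chi)\circ\rho+2\pi k$. Since $\{\rho<r\}$ has area $\pi r^2$, Theorem \ref{windingtheorem} gives
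\begin{equation}\label{lowerbound}
L^2\ge2\pi\int_0^1\big(\varphi(r)-\chi(r)+2\pi k\big)^2\,r^3\,dr.
\end{equation}
The integer $k$ does not change under a homotopy with fixed endpoints, so this proves (a).

In $\Diffc(\mathbb{R}^2)$ the same argument shows that $\Theta-\Theta_0=2\pi k$ for all pairs of distinct points of the plane. Two points outside the supports of both paths do not move, so $k=0$. Restricting the path to $D^2$ does not increase its length, and \eqref{lowerbound} applies to the restriction.

On the torus, lift both paths to the plane, starting from the periodic extension of $\eta_\chi$. The final maps differ by a translation, so again $\Theta-\Theta_0=2\pi k$. The lifts commute with lattice translations, so two points which differ by a lattice vector have winding zero. Hence $k=0$, and we conclude by restricting to one copy of $D^2$.
\end{proof}

By (b), the metric completion of either group contains an isometric copy of the Hilbert space $L^2([0,1],2\pi r^3dr)$. The same is true of the subgroup of $\Diffc(\mathbb{R}^2)$ supported in the open disc, since that subgroup contains the minimizing paths.

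\begin{corollary}\label{cutcorollary}
Let $u\in\mathcal{R}$, and consider the path $\eta_{tu}$, $0\le t\le t_1$, which for $c=0$ is the flow of $u(r)\partial_\theta$. For every $t_1$ it is the unique minimizer of the action $\frac12\int\lVert\dot\eta\rVert_{L^2}^2\,dt$ in its homotopy class in $\Diffmu(D^2)$. It minimizes among all paths with its endpoints if and only if $t_1\le t_{\mathrm{cut}}$, where $t_{\mathrm{cut}}$ is given by \eqref{cuttime}, and it is the only minimizer if $t_1<t_{\mathrm{cut}}$. If $u$ vanishes near $r=1$, then for every $t_1$ it is the unique minimizer in $\Diffc(\mathbb{R}^2)$ and in $\Diffmu(\mathbb{T}^2)$.
\end{corollary}

\begin{proof}
A path minimizes action exactly when it minimizes length and has constant speed. We compute
$$\lVert t_1u+2\pi k\rVert^2-\lVert t_1u\rVert^2=2\pi^2\Big(\pi k^2+4kt_1\int_0^1u\,r^3\,dr\Big),$$
which is nonnegative for all integers $k$ if and only if $t_1\le t_{\mathrm{cut}}$. So everything except uniqueness follows from Theorem \ref{distancetheorem}.

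In each case where uniqueness is claimed, the path still minimizes up to some time $t_2>t_1$. Any other minimizer on $[0,t_1]$, continued by $\eta_{tu}$ on $[t_1,t_2]$, is then a minimizer on $[0,t_2]$. By the first variation formula, a minimizer solves the Euler equation between its break times, and its velocity does not jump at them. Two such solutions which agree on $[t_1,t_2]$ agree everywhere, by uniqueness of smooth solutions of the Euler equation.
\end{proof}

\begin{remark}
Volume-preserving diffeomorphisms of $D^2\times S^1$ which commute with the translations along $S^1$ project to $\Diffmu(D^2)$, and axial motion only adds energy. Hence in that subgroup the flow of $u(r)\partial_\theta$ is shortest in its homotopy class for all time. This completes the contrast with \cite{WP}, where the same geodesic is shown to have infinitely many conjugate points in the axisymmetric subgroup whenever $u(2u+ru')>0$.
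\end{remark}

\section*{Solution of the Euler equation}

Being shortest paths, the curves $\eta_{tu}$ must solve the Euler equation even when $c\ne0$. In this section we find their pressure, their long-time behavior and the sign of their curvature.

\begin{theorem}\label{eulertheorem}
Let $u\in\mathcal{R}$, let $c$ satisfy \eqref{centers}, and put $C(t,r)=-\int_r^1c'(s)e^{itu(s)}\,ds$. The particle paths
$$z(t)=C(t,r)+re^{i(\theta+tu(r))}$$
define a smooth solution $X$ of the Euler equation on $D^2$ for all $t\in\mathbb{R}$, with pressure
\begin{equation}\label{pressure}
p(t,z)=\frac12u(1)^2\lvert z\rvert^2+\int_0^1u(s)u'(s)\,\big(s^2-\lvert z-C(t,s)\rvert^2\big)_+\,ds.
\end{equation}
If $u'\ne0$ almost everywhere on $\{c'\ne0\}$, then $X(t)$ converges uniformly to $X_\infty=u(r)\partial_\theta$ as $t\to\pm\infty$. The rate is $O(1/\lvert t\rvert)$ if $u'\neq0$ on the support of $c'$. On the other hand, at every time
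\begin{equation}\label{enstrophy}
\lVert\curl X(t)\rVert_{L^2}^2-\lVert\curl X_\infty\rVert_{L^2}^2=2\pi\int_0^1r^3u'(r)^2\Big(\frac1{\sqrt{1-\lvert c'(r)\rvert^2}}-1\Big)\,dr.
\end{equation}
\end{theorem}

\begin{proof}
The motion is smooth and incompressible by Lemma \ref{flatlemma}. Since $C_{rtt}=-u^2C_r$, the particle at $z\in\partial B_r$ has acceleration
\begin{equation}\label{acceleration}
F(r,z)=C_{tt}-u(r)^2(z-C),\qquad\text{and}\qquad\partial_rF(r,z)=-2uu'(z-C).
\end{equation}
Integrating from $r$ to $1$, where $F(1,z)=-u(1)^2z$, shows that the acceleration is $-\nabla p$.

For $z\in\partial B_r$ we have $\big\lvert\lvert z\rvert-r\big\rvert\le\lvert C\rvert$, so \eqref{killing} gives
$$\big\lvert X(t,z)-iu(\lvert z\rvert)z\big\rvert\le\lvert C_t\rvert+\big(\sup\lvert u\rvert+\sup\lvert u'\rvert\big)\lvert C\rvert.$$
Both $C$ and $C_t$ have the form $\int_r^1q(s)e^{itu(s)}\,ds$, with $q=-c'$ or $q=-iuc'$. If $q$ is smooth and $u'\ne0$ on its support, an integration by parts bounds this by $O(1/\lvert t\rvert)$, uniformly in $r$. Under the weaker hypothesis $q$ is an $L^1$ limit of such functions, so the integral still tends to zero uniformly.

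Now fix $t$ and use the coordinates $z=C(t,r)+re^{i\theta}$. Let $\nu=e^{i\theta}$ and $\tau=i\nu$, and put $J=1+C_r\cdot\nu$, where the dot is the Euclidean inner product. Then
\begin{equation}\label{coordinates}
\frac{\partial z}{\partial r}=J\nu+J_\theta\tau,\qquad\frac{\partial z}{\partial\theta}=r\tau,\qquad\nabla r=\frac\nu J,\qquad d\mu=Jr\,dr\,d\theta.
\end{equation}
For a vector $Y$ let $G=ru'(r)\,Y\cdot\nabla r$. Differentiating \eqref{killing} and \eqref{acceleration} along $Y$, we obtain
\begin{equation}\label{derivatives}
\nabla_YX=iuY+G\tau,\qquad\nabla_Y\nabla p=u^2Y+2uG\nu.
\end{equation}
In particular $\curl X=2u+ru'/J$. The means of $J$ and $1/J$ over $\theta$ are $1$ and $(1-\lvert c'\rvert^2)^{-1/2}$, and \eqref{enstrophy} follows.
\end{proof}

\begin{remark}
If $u$ is not constant, we can take $c'$ supported in an interval where $u'\ne0$. Thus every smooth non-rigid rotational flow is the limit, in both time directions, of an infinite-dimensional family of unsteady solutions. These may start arbitrarily close to it in $C^\infty$, and by taking $\lvert c'\rvert$ near one we can instead make the loss \eqref{enstrophy} as large as we like. This is a statement about a special family. It differs in kind from the nonlinear damping theorems \cite{BM,IJ}, which treat general small Gevrey perturbations of particular flows. To first order in $c$ our solutions are perturbations of angular wave number one, for which the linearized equation is known to be explicitly solvable \cite{SR}. If $c'$ is supported where $u$ is locally constant, they are vortices carried by a rigidly moving region of fluid, as in the quasi-periodic construction of \cite{CF}.
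\end{remark}

For $c=0$ the following result is due to Preston \cite{Preston}.

\begin{theorem}\label{curvaturetheorem}
Let $X$ be the velocity field of Theorem \ref{eulertheorem} at any time. Then the non-normalized sectional curvature of $\Diffmu(D^2)$ satisfies $\overline K(X,Y)\le0$ for every divergence-free field $Y$ tangent to the boundary.
\end{theorem}

\begin{proof}
Let $P$ be the orthogonal projection onto divergence-free fields tangent to the boundary, and let $Q=I-P$. On a flat domain the Gauss equation \cite{Misiolek} states that
$$\overline K(X,Y)=\llangle Q\nabla_XX,Q\nabla_YY\rrangle-\lVert Q\nabla_YX\rVert_{L^2}^2.$$
Since $Q\nabla_XX=-\nabla p$, the first term is $\int\nabla^2p(Y,Y)\,d\mu$. By \eqref{derivatives} we have $\nabla^2p(Y,Y)=\lvert\nabla_YX\rvert^2-G^2$, and therefore
$$\overline K(X,Y)=\lVert P\nabla_YX\rVert_{L^2}^2-\lVert G\rVert_{L^2}^2.$$

We estimate the first term by pairing with $i\nabla\psi$, where $\psi$ is smooth and vanishes on $\partial D^2$. In the coordinates \eqref{coordinates}, let $\kappa(r)$ be the mean of $\psi$ over $\theta$, and put $f=\psi-\kappa$. Integration by parts gives $\int uY\cdot\nabla\psi\,d\mu=-\int G\psi/r\,d\mu$. Also $\int G\kappa/r\,d\mu=0$, because the integrand is the derivative along $Y$ of a function of $r$. Hence
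$$\llangle\nabla_YX,i\nabla\psi\rrangle=\int G\,\Big(\partial_\nu\psi-\frac fr\Big)\,d\mu,$$
and it suffices to show that $\lVert\partial_\nu\psi-f/r\rVert_{L^2}\le\lVert\nabla\psi\rVert_{L^2}$.

By \eqref{coordinates} we have $\lvert\nabla\psi\rvert^2=(\partial_\nu\psi)^2+f_\theta^2/r^2$ and $J\partial_\nu\psi=f_r+\kappa'-J_\theta f_\theta/r$. The function $f$ has mean zero in $\theta$, vanishes at $r=1$, and is $O(r)$ at $r=0$, as is $f_\theta$. Using $J_{\theta\theta}=1-J$, we get
\begin{align*}
\lVert\nabla\psi\rVert_{L^2}^2-\Big\lVert\partial_\nu\psi-\frac fr\Big\rVert_{L^2}^2&=\int_0^1\!\!\int_0^{2\pi}\Big(\frac Jr\,(f_\theta^2-f^2)+2fJ\partial_\nu\psi\Big)\,d\theta\,dr\\
&=\int_0^1\frac1r\int_0^{2\pi}\Big(Jf_\theta^2+(1-2J)f^2\Big)\,d\theta\,dr.
\end{align*}
For fixed $r$, shift $\theta$ so that $J=1+\beta\cos\theta$ with $0\le\beta<1$, and write $f=\sum_{n\ne0}f_ne^{in\theta}$. The inner integral equals
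$$4\pi\sum_{n\ge2}\Big((n^2-1)\lvert f_n\rvert^2+\beta(n-1)(n+2)\re\big(f_n\overline{f_{n+1}}\big)\Big).$$
Since $\frac12(n-1)(n+2)+\frac12(n-2)(n+1)=n^2-2$, the inequality $2\lvert f_nf_{n+1}\rvert\le\lvert f_n\rvert^2+\lvert f_{n+1}\rvert^2$ shows that this is at least $4\pi\sum_{n\ge2}\lvert f_n\rvert^2\ge0$.
\end{proof}

We do not know whether every field of nonpositive curvature on the disc is a superposition of rigid rotations of discs, any two of which are nested or disjoint. One can ask the same about the geodesics which are shortest in their homotopy class for all time. It is also natural to look for an analogue of \eqref{distanceformula} on the curved surfaces of revolution in \cite{Preston}, which would require a replacement for the Cauchy transform.

\begin{thebibliography}{99}
\small

\bibitem{Arnold} V.~I. Arnold, Sur la g\'eom\'etrie diff\'erentielle des groupes de Lie de dimension infinie et ses applications \`a l'hydrodynamique des fluides parfaits, \emph{Ann. Inst. Fourier} 16 (1966).

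\bibitem{BM} J. Bedrossian and N. Masmoudi, Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations, \emph{Publ. Math. IH\'ES} 122 (2015).

\bibitem{BG} M. Benaim and J.-M. Gambaudo, Metric properties of the group of area preserving diffeomorphisms, \emph{Trans. Amer. Math. Soc.} 353 (2001).

\bibitem{BS} M. Brandenbursky and E. Shelukhin, The $L^p$-diameter of the group of area-preserving diffeomorphisms of $S^2$, \emph{Geom. Topol.} 21 (2017).

\bibitem{Brenier} Y. Brenier, The least action principle and the related concept of generalized flows for incompressible perfect fluids, \emph{J. Amer. Math. Soc.} 2 (1989).

\bibitem{CF} N. Crouseilles and E. Faou, Quasi-periodic solutions of the 2D Euler equation, \emph{Asymptot. Anal.} 81 (2013).

\bibitem{DHM} T.~D. Drivas, P. Heslin and G. Misio{\l}ek, Distance geometry and a hydrodynamical Hopf--Rinow criterion, arXiv:2610.03926.

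\bibitem{DMSY} T.~D. Drivas, G. Misio{\l}ek, B. Shi and T. Yoneda, Conjugate and cut points in ideal fluid motion, arXiv:2105.11869.

\bibitem{EM} D.~G. Ebin and J. Marsden, Groups of diffeomorphisms and the motion of an incompressible fluid, \emph{Ann. of Math.} 92 (1970).

\bibitem{ER} Y. Eliashberg and T. Ratiu, The diameter of the symplectomorphism group is infinite, \emph{Invent. Math.} 103 (1991).

\bibitem{FK} M. Fleeman and D. Khavinson, Approximating $\bar z$ in the Bergman space, arXiv:1509.01370.

\bibitem{GL} J.-M. Gambaudo and M. Lagrange, Topological lower bounds on the distance between area preserving diffeomorphisms, \emph{Bol. Soc. Brasil. Mat.} 31 (2000).

\bibitem{GP} B. Gustafsson and M. Putinar, \emph{Hyponormal Quantization of Planar Domains}, Lecture Notes in Math. 2199, Springer, 2017.

\bibitem{GP2} B. Gustafsson and M. Putinar, Quadrature domains packing, arXiv:2411.14124.

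\bibitem{IJ} A.~D. Ionescu and H. Jia, Axi-symmetrization near point vortex solutions for the 2D Euler equation, \emph{Comm. Pure Appl. Math.} 75 (2022).

\bibitem{Misiolek} G. Misio{\l}ek, Stability of flows of ideal fluids and the geometry of the group of diffeomorphisms, \emph{Indiana Univ. Math. J.} 42 (1993).

\bibitem{Preston} S.~C. Preston, Nonpositive curvature on the area-preserving diffeomorphism group, \emph{J. Geom. Phys.} 53 (2005).

\bibitem{Shnirelman} A.~I. Shnirelman, The geometry of the group of diffeomorphisms and the dynamics of an ideal incompressible fluid, \emph{Mat. Sb.} 128 (1985).

\bibitem{SR} R.~A. Smith and M.~N. Rosenbluth, Algebraic instability of hollow electron columns and cylindrical vortices, \emph{Phys. Rev. Lett.} 64 (1990).

\bibitem{WZ} G. Wang and M. Zhang, An $L^2$ Ahlfors--Beurling inequality in every dimension, arXiv:2610.37886.

\bibitem{WP} P. Washabaugh and S.~C. Preston, The geometry of axisymmetric ideal fluid flows with swirl, arXiv preprint (2014); \emph{Arnold Math. J.} 3 (2017).

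\end{thebibliography}

\end{document}
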